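\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\newcommand{\h}{\hat{h}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\trop}{\operatorname{trop}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\GL}{\operatorname{GL}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{definition}{Definition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Lower bounds on the N\'eron--Tate height along affine subvarieties of the moduli space $\Acal_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

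\begin{abstract}
Silverman's theorem towards Lang's height conjecture is extended from elliptic curves to the abelian varieties parametrized by any closed affine subvariety of $\Acal_g$, and in particular to every one-parameter family with a degenerate fibre. The lower bound is a multiple of the Faltings height, with a constant depending polynomially on the degree of the number field and on the number of places of split toric reduction.
\end{abstract}

Let $A$ be a principally polarized abelian variety of dimension $g$ over a number field $K\subseteq\overline{\QQ}$. The polarization determines a \emph{N\'eron--Tate height} $\h:A(\Kbar)\rightarrow\RR$, a non-negative quadratic form which vanishes exactly on the torsion points. Write $h(A/K)$ for the larger of $1$ and the Faltings height of $A$ over $K$, and $h(A)$ for the larger of $1$ and the stable Faltings height, so that $h(A)\leq h(A/K)$. We will call a point \emph{dense} if its multiples are Zariski dense in $A$. The conjecture of Lang and Silverman \cite{js:lower} predicts that every dense point $P\in A(K)$ satisfies
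$$\h(P)\geq C\,h(A/K),$$
with $C>0$ depending only on $g$ and $K$.

For elliptic curves there are two classical partial results. Silverman \cite{js:lang} proved the inequality with a constant depending on $[K:\QQ]$ and on the number of primes of split multiplicative reduction, and Hindry and Silverman \cite{hs} deduced the full conjecture from that of Szpiro. The second result now has counterparts in all dimensions. Looper and Yap \cite{ly} have proved the conjecture over function fields of characteristic zero, and Gao and Gu \cite{gg} have deduced it over number fields from a conjecture of Szpiro type. The unconditional results for $g\geq 2$ are more restrictive. They cover the twists of a fixed variety \cite{js:lower}, and varieties which are very degenerate at an \emph{archimedean} place, by work of David \cite{david} (see Masser \cite{masser} for examples, and Pazuki \cite{pazuki} for surfaces).

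Our subject is the extension of the first result, Silverman's theorem, to higher dimension. His proof relies on the fact that the $j$-line is affine, so that an elliptic curve of large height must degenerate somewhere. We will show that this property alone is enough. Let $\Acal_g$ be the moduli space of principally polarized abelian varieties over $\overline{\QQ}$. Call a finite place $v$ of $K$ \emph{split} if the torus in the $v$-adic uniformization of $A$ contains a copy of $\mathbb{G}_m$ defined over $K_v$. A split place is in particular one at which $A$ does not have potentially good reduction, and for $g=1$ the split places are those of split multiplicative reduction.

\begin{theorem}\label{thm:affine}
Let $V\subseteq\Acal_g$ be a closed affine subvariety. There is a constant $C>0$, depending only on $V$, with the following property. Suppose that $A/K$ has its moduli point on $V$, that $K$ has $r$ archimedean places, and that $A$ has $s$ split places. Then every dense point $P\in A(K)$ satisfies
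$$\h(P)\geq \frac{C\,h(A/K)}{(r+s)^{2g+1}\left(\log(r+s+1)\right)^{2g}}.$$
\end{theorem}

Taking $V=\Acal_1$ recovers the theorem of \cite{js:lang}, and taking $V$ to be a point recovers the case of twists. Since an irreducible curve is either complete or affine, the theorem applies to every one-parameter family having a fibre whose reduction is not potentially good, and to all twists of the members of such a family. No assumption is made on the Szpiro ratio, which is not known to be bounded in terms of $r$ and $s$ even when $g=1$. We stress that $\Acal_g$ itself is not affine for $g\geq 2$. The corresponding statement for \emph{all} abelian varieties of dimension $g$ is not proved here, and neither is the conjecture of Lang and Silverman.

Theorem~\ref{thm:affine} is deduced from a more technical statement, which does hold for all $A$. To each place $v$ we will attach a \emph{depth} $\delta_v\geq0$, which for a Tate curve with parameter $q$ is $-\log|q|_v$. Put $w_v=[K_v:\QQ_v]/[K:\QQ]$. Degrees of subvarieties are taken with respect to the polarization, a point having degree $1$.

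\begin{theorem}\label{thm:main}
There are constants $C_1, C_2, C_3>0$, depending only on $g$, with the following property. Let $T$ consist of one arbitrary place $v_0$ of $K$ together with all the finite places which are not split, suppose that
$$\delta=\sum_{v\in T}w_v\delta_v>0,\qquad\text{and set}\qquad \rho=\max\{2, h(A)/\delta\}.$$
Then the points $P\in A(K)$ with $\h(P)\leq C_1\delta$ lie in a finite union of translates $P_i+B_i$ of abelian subvarieties $B_i\subsetneq A_{\Kbar}$ such that
$$\sum_i\deg B_i\leq C_2(\rho\log\rho)^g.$$
In particular, every dense point $P\in A(K)$ satisfies
$$\h(P)\geq C_3\,\delta\,(\rho\log\rho)^{-2g}.$$
\end{theorem}

If one retains only the contribution of a single archimedean place, then Theorem~\ref{thm:main} is an estimate of the kind found by David \cite{david}, and is close to the counts of small points due to Masser and to Gaudron and R\'emond \cite{gr}; we claim nothing new in that case. An analogue of David's theorem over global function fields appears in the work of Hindry and Pacheco \cite{hp}. What Theorem~\ref{thm:affine} requires is that $v_0$ may be any place, however large its depth, and that the non-split places contribute at no cost, however many there are.

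As in \cite{js:lang}, the proof begins with the pigeon-hole principle, which produces many small points that are close together at $v_0$. For $g=1$ one can then add up lower bounds for local heights. For $g\geq 2$ the decomposition of $\h$ into local heights carries a negative constant comparable to $h(A)$, and this may swamp what is gained at $v_0$. We therefore apply the product formula to a determinant of theta functions of a large order $m$. Such determinants are a standard tool in transcendence theory, following Laurent, and have been applied to small points by Looper \cite{looper} and in \cite{ly}. The loss per row is $O(h(A)+\log m)$, while the gain per row is a multiple of $m\delta$. For large $m$ the determinant has to vanish, and a zero estimate completes the argument.

In the last section we specialize to one-parameter families. There the hypothesis of density can often be dropped, and for $S$-integral parameters the number of bad places plays no role.

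\section{Depths and determinants}\label{sec:setup}

Absolute values on number fields extend the usual ones on $\QQ$, and $\CC_v$ is the completion of an algebraic closure of $K_v$. We set $\epsilon_v=1$ if $v$ is archimedean and $\epsilon_v=0$ otherwise, and write $\langle a\rangle$ for the distance from $a\in\RR/\ZZ$ to $0$. Until Section~\ref{sec:affine}, the letters $c, c_1, c_2,\ldots$ denote positive constants depending only on $g$; the value of $c$ may change from one occurrence to the next. By $\gamma_v$ we mean non-negative constants which depend only on the place of $\QQ$ below $v$, and which vanish for all but finitely many such places.

If $v$ is finite, then Raynaud's uniformization \cite{bl} presents $A$ over $\CC_v$ as $E/\Lambda$. Here $E$ is an extension of an abelian variety $A_0$ with good reduction by a torus, say of dimension $t$ and with character group $X$. The valuation gives a homomorphism
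$$\trop:E(\CC_v)\rightarrow\operatorname{Hom}(X,\RR)$$
which embeds $\Lambda$ as a full lattice, and we identify the target with $\Lambda_\RR$. The polarization gives an isomorphism $\lambda:\Lambda\rightarrow X$, and $(y,\xi)=\xi(\lambda(y))$ extends to an inner product on $\Lambda_\RR$. The reduction is potentially good exactly when $t=0$.

\begin{definition}
The \emph{depth} $\delta_v$ of $A$ at $v$ is defined as follows.
\begin{enumerate}
\item[(a)] If $v$ is archimedean, $\delta_v$ is the largest diagonal entry of $\operatorname{Im}\tau$, maximized over the Siegel-reduced period matrices $\tau$ of $A(\CC_v)$.
\item[(b)] If $v$ is finite and $t>0$, then $\delta_v$ is the largest number for which there is a non-zero homomorphism $u:\Lambda\rightarrow\ZZ$ with
$$|\xi|^2\geq\delta_v\, u(\xi)^2\qquad\text{for all }\xi\in\Lambda_\RR.$$
\item[(c)] If the reduction at $v$ is bad but potentially good, $\delta_v=-\log|\pi_v|_v$, where $\pi_v$ is a uniformizer of $K_v$.
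\item[(d)] If the reduction at $v$ is good, $\delta_v=0$.
\end{enumerate}
\end{definition}

In case (b), $\delta_v^{-1/2}$ is the length of a shortest non-zero vector $u$ of the dual lattice; such a $u$ maps $\Lambda$ onto $\ZZ$. In cases (a) and (b) the depth is unchanged when $K$ is extended. In case (a) we have $\delta_v\geq\sqrt3/2$, and so
\begin{equation}\label{archsum}\sum_{v\mid\infty}w_v\delta_v\geq\frac{\sqrt3}{2}.\end{equation}

Let $L$ be a symmetric line bundle on $A_{\Kbar}$ which induces the polarization. Its square is the pull-back of the Poincar\'e bundle along the graph of the polarization, so the even powers of $L$ are defined over $K$ and rigidified at the origin. We give them their canonical metrics $\|\cdot\|_v$, for which the isomorphisms $[n]^*L^m\cong L^{mn^2}$ are isometries. For a section $f$ of $L^m$ over $\CC_v$, let $\|f\|_v$ be the supremum of $\|f(x)\|_v$ on $A(\CC_v)$. For a non-zero section defined over a number field $K'\supseteq K$, put
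$$H(f)=\sum_{v'}w_{v'}\log\|f\|_{v'},$$
where the sum is over the places of $K'$. This does not depend on $K'$.

We will use Faltings's comparison of heights \cite[Chapter~V, \S4]{fc}: if $h_0\geq 1$ is an ample Weil height on the minimal compactification of the moduli space with a fixed level structure, then the ratio of $h(A)$ to the value of $h_0$ at the moduli point of $A$ lies between two positive constants.

From now on, $m$ is an integer of the form $16n^2$ with $n\geq 1$, and $N=m^g$ is the dimension of $H^0(A,L^m)$.

\begin{lemma}\label{lem:basis}
The space $H^0(A_{\Kbar},L^m)$ has a basis $f_1,\ldots,f_N$ with $H(f_i)\leq c_1h(A)$ for all $i$.
\end{lemma}

\begin{proof}
We first find one small section of $L^4$. This bundle is very ample and normally generated \cite[\S7.3]{birk}. The moduli space with full level $3$ structure may therefore be covered by finitely many affine open sets $U$, over each of which the sections of $L^4$ on the universal family have a basis $Z=(Z_0,Z_1,\ldots)$, and $[2]^*Z_i=F_i(Z)$ for quartic forms $F_i$ with coefficients in $\Ocal(U)$. The $F_i$ have no common zero on the family, so the Nullstellensatz gives identities $Z_i^k=\sum_jG_{ij}(Z)F_j(Z)$ on it, where the $G_{ij}$ are forms of degree $k-4$ over $\Ocal(U)$.

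Fix affine coordinates on each $U$, and suppose that $A_{\Kbar}$ is the fibre above $a\in U$. Writing $|\cdot|_v$ also for the maximum norm, the identities give
$$\log|F(z)|_v\geq 4\log|z|_v-\beta_v,\qquad\beta_v=c\log^+|a|_v+\gamma_v,$$
whenever $z$ is a coordinate vector of a point $x\in A(\CC_v)$. By a telescoping sum,
$$\log\|Z_0(x)\|_v=\log|z_0|_v-\lim_{j\rightarrow\infty}4^{-j}\log|F^j(z)|_v\leq\beta_v/3.$$
Summing over the places of a field of definition, and comparing heights, we obtain $H(Z_0)\leq c(1+h(a))\leq c_1h(A)$.

The section $f=[2n]^*Z_0$ of $L^m$ has the same norms as $Z_0$. For $b\in A[m]$ there is an isomorphism $t_b^*L^m\cong L^m$, where $t_b$ is translation by $b$. Since $[m]\circ t_b=[m]$, there is also an isomorphism between the $m^2$-th powers of these two bundles which is an isometry at every place. After scaling by an element of $\Kbar^*$, the first isomorphism is an $m^2$-th root of the second, and so is an isometry at every place as well. We may thus regard each $t_b^*f$ as a section of $L^m$ with $H(t_b^*f)=H(Z_0)$. These sections span a non-zero subspace which is stable under the theta group of $L^m$. As that group acts irreducibly \cite[\S1, Theorem~2]{mumford}, they include a basis.
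\end{proof}

Given sections $f_1,\ldots,f_N$ of $L^m$ and points $Q_1,\ldots,Q_N$, set
$$\Delta=\det\left(f_i(Q_k)\right)\in\bigotimes_{k=1}^N L^m|_{Q_k}.$$
If all of these are defined over $K'$, and $\Delta\neq0$, the product formula reads
\begin{equation}\label{product}\sum_{v'}w_{v'}\log\|\Delta\|_{v'}=-m\sum_{k=1}^N\h(Q_k).\end{equation}
Expanding the determinant gives the trivial estimate
\begin{equation}\label{trivial}\log\|\Delta\|_v\leq\sum_i\log\|f_i\|_v+\epsilon_v gN\log m.\end{equation}
The next lemma gives a condition under which this can be improved.

\begin{lemma}\label{lem:det}
Let $\chi:A(\CC_v)\rightarrow\RR/\ZZ$ be a map, and let $\beta\geq 1$ and $\eta\geq0$. Suppose that $H^0(A_{\CC_v},L^m)$ is a direct sum of subspaces $W_j$, indexed by $j\in\ZZ/m\ZZ$ and each of dimension $m^{g-1}$, and that the components $f^{(j)}\in W_j$ of any section $f$ satisfy
\begin{equation}\label{decay}\|f^{(j)}(x)\|_v\leq \beta\,\|f\|_v\exp\left(-\eta\,\langle\chi(x)+j/m\rangle^2\right)\end{equation}
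for all $x\in A(\CC_v)$. If $\langle\chi(Q_k)\rangle\leq1/8$ for all $k$, then
$$\log\|\Delta\|_v\leq\sum_i\log\|f_i\|_v-\frac{\eta N}{128}+N\log \beta+\epsilon_vN\log(mN).$$
\end{lemma}

\begin{proof}
By multilinearity, $\Delta$ is a sum of $m^N$ determinants $\det(f_i^{(j_i)}(Q_k))$. One of these vanishes if some $j$ occurs more than $m^{g-1}$ times among the $j_i$, so in a non-zero one every $j$ occurs exactly $m^{g-1}$ times. At least half of its rows then have $\langle j_i/m\rangle\geq1/4$, and the entries of such a row have norm at most $\beta\|f_i\|_v\exp(-\eta/64)$. The other entries have norm at most $\beta\|f_i\|_v$. It remains to expand each determinant and to note that $m^NN!\leq(mN)^N$.
\end{proof}

\section{The archimedean places}

In this section $v$ is archimedean. We write $A(\CC_v)=\CC^g/(\ZZ^g+\tau\ZZ^g)$, where $\tau$ is a reduced matrix realizing $\delta_v$, and put $Y=\operatorname{Im}\tau$ and $Y[\xi]=\xi^TY\xi$. Reduction theory \cite[Chapter~V]{igusa} gives
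\begin{equation}\label{reduced}\frac{\sqrt3}{2}\leq Y_{11}\leq\cdots\leq Y_{gg}=\delta_v\qquad\text{and}\qquad Y[\xi]\geq \kappa\sum_iY_{ii}\xi_i^2,\end{equation}
with $\kappa>0$ depending only on $g$. For $z\in\CC^g$ let $\xi=Y^{-1}\operatorname{Im}z$. The last coordinate of $\xi$ defines a homomorphism
$$\chi_v:A(\CC_v)\rightarrow\RR/\ZZ.$$

\begin{lemma}\label{lem:arch}
If $\langle\chi_v(Q_k)\rangle\leq1/8$ for all $k$, then
$$\log\|\Delta\|_v\leq\sum_i\log\|f_i\|_v-\frac{\pi\kappa}{256}\,mN\delta_v+cN\log m.$$
\end{lemma}

\begin{proof}
As $m$ is even, the sections of $L^m$ are the entire functions with
$$f(z+a+\tau b)=\exp\left(-\pi im\,b^T\tau b-2\pi im\,b^Tz\right)f(z)\qquad(a,b\in\ZZ^g),$$
and $\|f(z)\|_v=|f(z)|\exp(-\pi mY[\xi])$. Expand such a function as
$$f(z)=\sum_{y\in\ZZ^g}a_y\exp(2\pi i\,y^Tz).$$
The functional equation relates only those coefficients whose indices are congruent modulo $m$, and leaves one free coefficient in each class. Hence the terms with $y_g\equiv j\pmod m$ add up to a section $f^{(j)}$, and we obtain a decomposition into subspaces $W_j$ of dimension $m^{g-1}$.

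The term indexed by $y$ has norm
$$|a_y|\exp\left(\pi Y[y]/m\right)\exp\left(-\pi mY[\xi+y/m]\right)$$
at $z$. This is at most $\|f\|_v$ for every $\xi$, because the term is the average of $f(z+x)\exp(-2\pi i\,y^Tx)$ over $x\in\RR^g/\ZZ^g$. Taking $\xi=-y/m$ gives $|a_y|\exp(\pi Y[y]/m)\leq\|f\|_v$. By \eqref{reduced}, then, $\|f^{(j)}(z)\|_v$ is at most $\|f\|_v$ times
$$\left(\prod_{i<g}\sum_{k\in\ZZ}e^{-\pi \kappa mY_{ii}(\xi_i+k/m)^2}\right)\sum_{k\in\ZZ}e^{-\pi \kappa m\delta_v(\xi_g+j/m+k)^2}.$$
Each of the first $g-1$ sums is at most $cm$. In the last sum, one half of the exponent suffices for uniform convergence, so that sum is at most
$$c\exp\left(-\tfrac12\pi\kappa m\delta_v\langle\xi_g+j/m\rangle^2\right).$$
Thus \eqref{decay} holds with $\beta=(cm)^g$ and $\eta=\pi\kappa m\delta_v/2$, and Lemma~\ref{lem:det} applies.
\end{proof}

\section{The finite places}

Now let $v$ be finite, and suppose first that $t>0$. With $u:\Lambda\rightarrow\ZZ$ as in the definition of $\delta_v$, the map $u\circ\trop$ induces a homomorphism
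$$\chi_v:A(\CC_v)\rightarrow\RR/\ZZ.$$

\begin{lemma}\label{lem:toric}
If $\langle\chi_v(Q_k)\rangle\leq1/8$ for all $k$, then
$$\log\|\Delta\|_v\leq\sum_i\log\|f_i\|_v-\frac{1}{256}\,mN\delta_v.$$
\end{lemma}

\begin{proof}
We recall the Fourier expansion of non-archimedean theta functions (see \cite[\S5]{bl} and \cite{frss}, and \cite{djs} for the canonical metric). The pull-back of $L^m$ to $E$ comes from a line bundle on $A_0$ inducing $m$ times a principal polarization. A section $f$ of $L^m$ expands on $E$ as a sum $\sum_{y\in\Lambda}f_y$, where $f_y$ has weight $\lambda(y)$ for the torus. The periodicity of $f$ relates only those terms whose indices are congruent modulo $m\Lambda$, and the sections supported on one congruence class form a space of dimension $m^{g-t}$. As $m$ is even, the expansion may be normalized so that the canonical metric is $\exp(-m|\xi|^2/2)$ times the model metric coming from $A_0$, where $\xi=\trop(x)$. Finally, for $\xi$ in the image of $\trop$, the supremum over a fibre is the Gauss norm:
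$$\sup_{\trop(x)=\xi}\|f(x)\|_v=\max_{y\in\Lambda}\ a_y\exp\left(-(y,\xi)-\frac m2|\xi|^2\right),$$
where $a_y$ is the model norm of the coefficient of $f_y$.

Completing the square, the right side is
$$\max_{y\in\Lambda}\ b_y\exp\left(-\frac m2\left|\xi+\frac ym\right|^2\right),\qquad b_y=a_y\exp\left(\frac{|y|^2}{2m}\right).$$
The image of $\trop$ is divisible, so we may take $\xi=-y/m$ and find that $b_y\leq\|f\|_v$.

Let $f^{(j)}$ be the sum of the terms with $u(y)\equiv j\pmod m$. As $u$ is surjective, this gives a decomposition into subspaces of dimension $m^{t-1}m^{g-t}=m^{g-1}$. For the indices occurring in $f^{(j)}$ we have
$$\left|\xi+y/m\right|^2\geq\delta_v\,u(\xi+y/m)^2\geq\delta_v\langle\chi_v(x)+j/m\rangle^2.$$
So \eqref{decay} holds with $\beta=1$ and $\eta=m\delta_v/2$, and Lemma~\ref{lem:det} applies.
\end{proof}

At a place which is not split, the hypothesis of Lemma~\ref{lem:toric} can be met without the pigeon-hole principle. Let $e$ be the order of $\GL_g(\ZZ/3\ZZ)$.

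\begin{lemma}\label{lem:nonsplit}
If $t>0$ and $v$ is not split, then $\chi_v(eP)=0$ for all $P\in A(K_v)$.
\end{lemma}

\begin{proof}
The uniformization is canonical, so the absolute Galois group of $K_v$ acts on $\Lambda$, through a finite group $G\subseteq\GL(\Lambda)$, compatibly with $\trop$. By Minkowski's lemma, $\#G$ divides $e$. As $v$ is not split, $G$ fixes no non-zero vector of $\Lambda_\RR=\operatorname{Hom}(X,\RR)$, and so $\sum_{\sigma\in G}\sigma$ annihilates $\Lambda_\RR$. The image of $P$ in $\Lambda_\RR/\Lambda$ is fixed by $G$, and is therefore killed by $\#G$.
\end{proof}

It remains to treat the bad places with $t=0$. Here the rational points are confined by the action of inertia, as they are for the twists studied in \cite{js:lower}. We will use the fact that $A$ is semistable over $K(A[12])$, a Galois extension of $K$ of degree at most $c$.

\begin{lemma}\label{lem:additive}
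If the reduction at $v$ is bad but potentially good, and $Q_k\in A(K_v)$ for all $k$, then
$$\log\|\Delta\|_v\leq\sum_i\log\|f_i\|_v-c\,mN\delta_v.$$
\end{lemma}

\begin{proof}
Let $R$ be the ring of integers in the completed maximal unramified extension of $K_v(A[12])$, and let $\pi$ be a uniformizer, so that $-\log|\pi|_v\geq c\delta_v$. Over $R$, the variety $A$ extends to an abelian scheme $\Ncal$, with special fibre $\bar A$, say. The even powers of $L$ extend as well, and the resulting model metrics are the canonical ones. The inertia group of $K_v$ acts on $\bar A$ by automorphisms which preserve the polarization and fix the reduction of every point of $A(K_v)$. As the reduction over $K_v$ is bad, one of these automorphisms, say $\sigma$, is not the identity \cite[\S2]{st}.

Let $\Theta$ be a theta divisor on $\bar A$. Being ample, $\Theta$ is not stable under translation by the non-zero abelian subvariety $(\sigma-1)\bar A$. After a translation we may therefore suppose that $\Theta$ passes through $0$ but does not contain this subvariety. Then $(\sigma-1)^*\Theta$ is an effective divisor containing all the fixed points of $\sigma$. Up to numerical equivalence we have
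$$8\Theta-(\sigma-1)^*\Theta\equiv4\Theta+(\sigma+1)^*\Theta,$$
and the right side is ample. Since every ample line bundle on an abelian variety has a non-zero section, there is a non-zero section of $L^8$ on $\bar A$ which vanishes at the fixed points of $\sigma$. It lifts to a section $\phi$ on $\Ncal$, and $\|\phi(Q_k)\|_v\leq|\pi|_v$ for all $k$.

Multiplication by $\phi^{m/16}$ is injective on the special fibre. Consequently, $\phi^{m/16}H^0(\Ncal,L^{m/2})$ is a direct summand of $H^0(\Ncal,L^m)$, of rank $N/2^g$. Extend a basis of this summand to a basis of $H^0(\Ncal,L^m)$. The determinant formed from this basis and the points $Q_k$ has norm at most $|\pi|_v^{mN/2^{g+4}}$. The coordinates of $f_i$ in this basis have absolute value at most $\|f_i\|_v$, and the lemma follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

For a subset $\Sigma\subseteq A(\Kbar)$, write $\Sigma(g)$ for the set of sums of $g$ elements of $\Sigma$. We need the following case of Philippon's zero estimate \cite[Th\'eor\`eme~2.1]{philippon}. It is obtained by embedding $A$ with $L^4$, so that the sections of $L^m$ are given by forms of degree $m/4$, and the addition law by forms of bidegree $(2,2)$ \cite{lr}.

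\begin{lemma}\label{lem:zero}
Let $\Sigma\subseteq A(\Kbar)$ be a finite set containing $0$. If a non-zero section of $L^m$ vanishes on $\Sigma(g)$, then there is an abelian subvariety $B\subsetneq A_{\Kbar}$ with
$$\#\left((\Sigma+B)/B\right)\deg B\leq c\,m^g.$$
\end{lemma}

Let $T$, $\delta$ and $\rho$ be as in the theorem, and let $C_1>0$ be a constant to be chosen below. At places of potentially good reduction we put $\chi_v=0$. The points $P\in A(K)$ with $\h(P)\leq C_1\delta$ are finite in number. Cut $\RR/\ZZ$ into $8g$ arcs of equal length, and sort these points into at most $8g$ classes according to the arc containing $\chi_{v_0}(eP)$. Let $\Gamma$ be one of the classes, choose $P_0\in\Gamma$, and set
$$\Sigma=\{e(P-P_0):P\in\Gamma\}.$$
Every $Q\in\Sigma(g)$ then satisfies
$$\h(Q)\leq4e^2g^2C_1\delta\qquad\text{and}\qquad\langle\chi_v(Q)\rangle\leq\frac18\quad\text{for all }v\in T.$$
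The second inequality holds at $v_0$ by construction, and at the other places of $T$ by Lemma~\ref{lem:nonsplit}.

Take the basis of Lemma~\ref{lem:basis}, defined over $K'$, and suppose that $\Delta\neq0$ for some $Q_1,\ldots,Q_N\in\Sigma(g)$. Each place $v'$ of $K'$ above a place $v$ of $K$ is induced by a $K$-embedding of $K'$ into $\CC_v$. Such an embedding may move the $f_i$, but it fixes the $Q_k$. Hence Lemmas~\ref{lem:arch}, \ref{lem:toric} and~\ref{lem:additive} give
$$\log\|\Delta\|_{v'}\leq\sum_i\log\|f_i\|_{v'}-c_2mN\delta_v+\epsilon_vc_3N\log m$$
at \emph{every} $v'$ above a place $v\in T$ with $\delta_v>0$, where we may take $c_3\geq g$. At all remaining places we use \eqref{trivial}. Inserting these bounds in \eqref{product} and dividing by $mN$, we obtain
\begin{equation}\label{main}c_2\delta\leq4e^2g^2C_1\delta+\frac{c_1h(A)+c_3\log m}{m}.\end{equation}

Now choose $m$, of the form $16n^2$, between $c_4\rho\log\rho$ and $4c_4\rho\log\rho$, where $c_4\geq16$. As $1\leq h(A)\leq\rho\delta$, the last term of \eqref{main} is at most
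$$\delta\,\frac{c_1+c_3\log(4c_4\rho\log\rho)}{c_4\log\rho},$$
and this is at most $c_2\delta/2$ for all $\rho\geq2$ once $c_4$ is large enough. With $C_1=c_2/(16e^2g^2)$, the inequality \eqref{main} is false.

So all of the determinants vanish. The matrix of values of the $f_i$ on $\Sigma(g)$ has rank less than $N$, which means that a non-zero section of $L^m$ vanishes on $\Sigma(g)$. By Lemma~\ref{lem:zero}, the set $\Sigma$ lies in at most $cm^g/\deg B$ translates of a proper abelian subvariety $B$. The inverse image under $[e]$ of each translate consists of at most $e^{2g}$ translates of $B$, so $\Gamma$ is covered by translates of total degree at most $ce^{2g}m^g$. Adding over the classes proves the first assertion.

Finally, let $P\in A(K)$ be dense, and let $k$ be the integer part of $C_2(\rho\log\rho)^g$. A translate of a proper abelian subvariety contains at most one multiple of $P$, and there are at most $k$ translates in the covering. One of $0,P,\ldots,kP$ therefore has height greater than $C_1\delta$, and so $k^2\h(P)>C_1\delta$. This is the second assertion, with $C_3=C_1/C_2^2$.

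\section{Proof of Theorem~\ref{thm:affine}}\label{sec:affine}

We must show that, on an affine subvariety, the depths account for a fixed proportion of the height. We begin with the difference between $h(A/K)$ and $h(A)$, for which no hypothesis is needed.

\begin{lemma}\label{lem:unstable}
There is a constant $c$, depending only on $g$, such that
$$h(A/K)\leq h(A)+c\sum_vw_v\delta_v.$$
\end{lemma}

\begin{proof}
Let $F=K(A[12])$, let $\mathfrak{D}$ be the different of $F/K$, and let $\Ncal$ and $\Ncal'$ be the N\'eron models of $A$ over $\Ocal_K$ and $\Ocal_F$. The Weil restriction of $\Ncal'$ to $\Ocal_K$ is smooth, so the trace map from its generic fibre to $A$ extends to a map into $\Ncal$. On Lie algebras, this says that $\operatorname{Tr}_{F/K}$ carries $\Lie\Ncal'$ into $\Lie\Ncal$. As $\Lie\Ncal'$ is an $\Ocal_F$-module, it follows that
$$\Lie\Ncal\otimes\Ocal_F\subseteq\Lie\Ncal'\subseteq\Lie\Ncal\otimes\mathfrak{D}^{-1}.$$
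Taking arithmetic degrees, we have
$$h(A/K)-h(A)\leq g\,\frac{\log\operatorname{Norm}\mathfrak{D}}{[F:\QQ]}\leq g\left(\sum_{v\text{ bad}}-w_v\log|\pi_v|_v+\log(6[F:K])\right).$$
The second step is the usual bound for the different of a Galois extension, together with the fact that $F/K$ is unramified away from $6$ and the bad places.

In view of \eqref{archsum}, it suffices to show that $-\log|\pi_v|_v\leq c\delta_v$ at each bad place. For $t=0$ this holds by definition. For $t>0$, the inner product on $\Lambda$ takes values in $\ell\ZZ$, where $\ell=-\log|\pi|_v$ for a uniformizer $\pi$ of a completion of $F$ above $v$. Its determinant is then at least $\ell^t$, and Hermite's inequality for the dual lattice gives $1/\delta_v\leq c/\ell$. Since $-\log|\pi_v|_v\leq[F:K]\,\ell$, we are done.
\end{proof}

Write $\delta_v'=\delta_v$ in cases (a) and (b) of the definition, and $\delta_v'=0$ in the other two. Then $\delta'_v$ is unchanged by extension of $K$, and so is $\sum_v w_v\delta_v'$.

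\begin{lemma}\label{lem:boundary}
Let $U$ be a closed subvariety of an affine space over $\overline{\QQ}$, and let $U\rightarrow\Acal_g$ be a finite morphism. There are constants $c$ and $\gamma_v$, depending only on these data, such that if $a\in U(\overline{\QQ})$ maps to the moduli point of $A$, then
\begin{equation}\label{localboundary}\log^+|a|_v\leq c\,\delta'_v+\gamma_v\end{equation}
at every place of a field of definition of $a$ and $A$. Moreover, $h(A)\leq c(1+h(a))$.
\end{lemma}

\begin{proof}
Let $\Acal_{g,\nu}$ denote the moduli space with full level $\nu$ structure. Replacing $U$ by the components of a finite normal cover, we may assume that $U$ is normal and irreducible and that the morphism lifts to $\Acal_{g,12}$. The last assertion then follows from the comparison of heights recalled in Section~\ref{sec:setup}.

For $\nu=3$ and $\nu=4$, choose a smooth projective toroidal compactification of $\Acal_{g,\nu}$ over $\ZZ[1/\nu,\zeta_\nu]$, with boundary divisor $D$ \cite[Theorems~IV.6.7 and~V.5.8]{fc}. We use $\nu=4$ at the places above $3$, and $\nu=3$ elsewhere. Choose a normal projective compactification $\overline{U}$ of $U$ which maps to the toroidal compactification. Because $U\rightarrow\Acal_{g,\nu}$ is proper, the inverse image of $D$ is all of $\overline{U}\setminus U$. The polar divisors of the coordinates on $U$ are thus bounded by a multiple of the pull-back of $D$, and so
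$$\log^+|a|_v\leq c\,\lambda_{D,v}+\gamma_v,$$
where $\lambda_{D,v}$ is a local height for $D$, evaluated at the image of $a$.

At a finite place, we take for $\lambda_{D,v}$ the intersection number with $D$ on the integral model. This is zero if $t=0$. Otherwise the point reduces to the stratum attached to a cone with generators $b_1,\ldots,b_k$, where $k\leq g(g+1)/2$. The $b_i$ are non-zero positive semi-definite rational quadratic forms on $\Lambda$, and belong to a fixed finite list up to change of basis. By the description of the boundary charts \cite[Theorems~IV.5.7 and~IV.6.7]{fc}, the generators may be scaled, once and for all, so that
$$\lambda_{D,v}=\sum_i\ell_i\qquad\text{and}\qquad|\xi|^2=\sum_i\ell_i\,b_i(\xi),$$
where $\ell_i\geq0$ is the intersection number with the $i$-th branch of $D$. Each $b_i$ is a combination, with positive coefficients, of squares of rational linear forms. Hence $b_i\geq u_i^2/c$ for some non-zero $u_i:\Lambda\rightarrow\ZZ$. It follows that $\ell_i\leq c\delta_v'$ for each $i$, and so $\lambda_{D,v}\leq c\delta_v'$.

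At an archimedean place, the reduced matrices $\tau$, with their finitely many level structures, are covered by finitely many toroidal charts. In these, the branches of $D$ have equations $\exp(2\pi i\,l(\tau))=0$ for fixed rational linear forms $l$ in the entries of $\tau$ \cite{amrt}. Every entry of $\operatorname{Im}\tau$ is at most $\delta_v'$ in absolute value, so $\lambda_{D,v}\leq c\delta_v'+c$.
\end{proof}

To prove the theorem, apply Lemma~\ref{lem:boundary} with $U=V$. Summing \eqref{localboundary} over all places, and using \eqref{archsum} to absorb the constants, we obtain $h(A)\leq c\sum_vw_v\delta_v'$. With Lemma~\ref{lem:unstable} this gives
$$h(A)\leq h(A/K)\leq c\sum_vw_v\delta_v,$$
where $c$ depends only on $V$. Among the $r+s$ places of $K$ which are archimedean or split, let $v_0$ be one at which $w_v\delta_v$ is largest. In the notation of Theorem~\ref{thm:main}, we then have
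\begin{equation}\label{rho}\delta\geq\frac{h(A/K)}{c(r+s)}\qquad\text{and}\qquad\rho\leq\max\{2, c(r+s)\},\end{equation}
and Theorem~\ref{thm:affine} follows.

\section{Specific results for one-parameter families}

In a family whose generic member is simple there may still be infinitely many fibres which are not simple, and on these a point of infinite order need not be dense. The bound on degrees in Theorem~\ref{thm:main} allows us to include such points.

\begin{proposition}
Let $V\subseteq\Acal_g$ be an irreducible closed curve which is not complete, and whose generic member is geometrically simple. There are constants $C, C'>0$, depending only on $V$, and for each $k\geq2$ a finite subset $V_k\subseteq V$, with the following property. If the moduli point of $A/K$ lies on $V\setminus V_k$, and $r+s\leq k$, then
$$\#\left\{P\in A(K):\h(P)\leq \frac{C}{k}\,h(A/K)\right\}\leq C'(k\log k)^g,$$
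and every point $P\in A(K)$ of infinite order satisfies
$$\h(P)\geq\frac{C\,h(A/K)}{(C')^2\,k^{2g+1}(\log k)^{2g}}.$$
\end{proposition}

\begin{proof}
By \eqref{rho} and Theorem~\ref{thm:main}, for suitable $C$ and $C'$ the set in question is covered by translates of proper abelian subvarieties, of total degree at most $C'(k\log k)^g$. The abelian varieties containing a non-zero proper abelian subvariety of degree at most a given bound form a closed subset of $\Acal_g$. By hypothesis this subset does not contain $V$, and so it meets $V$ in a finite set $V_k$. Away from $V_k$ all of the translates are points. The last claim follows on applying the first to the multiples of $P$.
\end{proof}

It is also possible to dispense with the count of bad places when the parameter is integral. Let $F\in\ZZ[x]$ be square-free of degree $2g$, and for $F(a)\neq0$ let $J_a$ be the Jacobian of the curve
$$y^2=F(x)(x-a).$$

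\begin{proposition}
There is a constant $C>0$, depending only on $F$, with the following property. Let $S$ be a finite set of places of $K$ containing the archimedean ones, let $k=\#S+1$, and let $a$ be an $S$-integer of $K$ with $F(a)\neq0$. Then every dense point $P\in J_a(K)$ satisfies
$$\h(P)\geq\frac{C\,(1+h(a))}{k^{2g+1}(\log k)^{2g}}.$$
\end{proposition}

\begin{proof}
As $a$ approaches infinity or a root of $F$, exactly two branch points collide, and the stable limit is an irreducible curve with a node. The Jacobian therefore degenerates at each of these points, and the moduli map on the affine curve $F(a)\neq0$ is finite. Apply Lemma~\ref{lem:boundary} to this curve, with coordinates $a$ and $1/F(a)$. We find that $h(J_a)\leq c(1+h(a))$ and, using \eqref{archsum}, that
$$1+h(a)=1+\sum_{v\in S}w_v\log^+|a|_v\leq c\sum_{v\in S}w_v\delta_v.$$
Now apply Theorem~\ref{thm:main}, choosing $v_0\in S$ to maximize $w_v\delta_v$.
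\end{proof}

For example, the conjecture of Lang and Silverman (with the stable height) holds for the varieties $J_a/\QQ$ with $a=b/2^j$, although these have arbitrarily many bad primes. When $a$ stays in a compact set of real numbers avoiding the roots of $F$, the period matrices remain bounded and the archimedean theorem of \cite{david} gives no such bound.

\begin{remark}
The affine hypothesis marks a real limit of the method. For $g\geq2$ the space $\Acal_g$ contains complete curves. Along one of these, $\sum_v w_v\delta'_v$ is bounded while $h(A)$ is not, and so for a member with everywhere good reduction the bound of Theorem~\ref{thm:main} decreases as the height grows. To extend Silverman's theorem to all of $\Acal_g$ by this route, one would need to show that
$$h(A)\leq C\sum_vw_v\delta_v,$$
with $C$ depending only on $g$, $K$ and $s$. This is a weak form of Szpiro's conjecture for abelian varieties, and we do not know how to prove it.
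\end{remark}

\end{document}
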